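# There are no finite-volume hyperbolic Coxeter polytopes in dimension 30 or more

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

A basic open problem on hyperbolic reflection groups is to find the largest $n$ for which $\mathbb H^n$ contains a Coxeter polytope of finite volume. The largest known example has $n=21$ (Borcherds [Bo]).

In 1984 Vinberg [V1] proved $n\le 29$ under the extra hypothesis that the polytope is compact or arithmetic. These cases have since been improved, to $n\le17$ for compact polytopes (Kolpakov [Ko]) and to $n\le21$ for noncompact arithmetic ones (Esselmann [Es]).

Without an extra hypothesis, the known bounds are much weaker:

* $n\le995$ (Prokhorov [Pr] and Khovanskii [Kh], 1986);
* $n\le81$ (Guo and Zheng [GZ], November 2026);
* $n\le57$ (Kolpakov [Ko], November 2026), the best previous bound.

We show that Vinberg's bound needs neither compactness nor arithmeticity.

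**Theorem.** *A finite-volume Coxeter polytope in $\mathbb H^n$ has $n\le29$. Equivalently, for $n\ge30$ no lattice in $\operatorname{Isom}(\mathbb H^n)$ is generated by reflections.*

We do not determine the exact maximum, which now lies between 21 and 29.

**Method.** Ma and Zheng [MZ] classify the compact Coxeter 4-polytopes with eight facets. They paste together elliptic blocks of the Gram matrix, treat all large labels as one case, and leave the distances between disjoint facets as unknowns. They then test the result against the Lorentzian signature.

Elliptic blocks and the signature also appear in our proof, which works by averaging over the boundary. The rank-two blocks and the unknown distances combine into one positive measure $\nu$ (§2). Two positivity inequalities bound the ratio area/volume from above in terms of $\nu$ (§4). The signature condition bounds it from below (§5). For $n\ge30$ the bounds are incompatible (§6). Unlike the three earlier general bounds, the proof does not count faces.

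Using a positive definite test function with sign conditions is the idea of Delsarte [De] and Cohn–Elkies [CE]. The tensor in §4 is modelled on the harmonic tensors and Poincaré series attached to totally geodesic hypersurfaces [La, KM].

## 2. The pair measure

Suppose throughout that $n\ge30$ and that
$$P=\{x\in\mathbb H^n:\langle x,e_i\rangle\le0\text{ for all }i\}$$
is a finite-volume Coxeter polytope in the hyperboloid model, with unit normals $e_i$. Put
$$V=\operatorname{vol}P,\qquad A=\operatorname{area}\partial P,\qquad D=A/V,\qquad m=(n-3)/2 .$$

We use the following standard facts [V2]. The polytope has finitely many facets and is a strict fundamental domain for its reflection group $\Gamma$. For $i\neq j$, either $\langle e_i,e_j\rangle=0$ or $\langle e_i,e_j\rangle\le-\frac12$.

A *mirror* is the fixed hyperplane $H$ of a reflection in $\Gamma$. Let $e_H$ be a unit normal to it. For a point $x$ at distance $t$ from $H$, write
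$$a=\sinh t=|\langle x,e_H\rangle|,\qquad u=\tanh t,\qquad \xi=1-u^2=\frac1{1+a^2},$$
with a subscript $H$ when needed. Note that $du=\xi^{3/2}da$.

Almost every $x\in\partial P$ lies on exactly one mirror $H_x$. For such $x$ put $s_H=|\langle e_H,e_{H_x}\rangle|$, so that $s_H^2\le 1+a_H^2$. We write $\mathbb E$ for the average over $\partial P$.

**Lemma 1.** *The series $\Theta=\sum_H\xi_H^{n/2}$ converges locally uniformly. In each cusp it is $O(z)$, where $z$ is the upper half-space height. Hence $\mathbb E\,\Theta<\infty$.*

*Proof.* Unfolding gives $\int_P\Theta=\frac A2\int_{\mathbb R}dt/\cosh t<\infty$. Each term changes by a factor at most $e^{nd}$ over a distance $d$, so the convergence is locally uniform.

Put an ideal vertex at $\infty$ and use coordinates $(y,z)$. The vertical mirrors form finitely many equally spaced parallel families, and contribute $O(z)$.

The other mirrors miss some horoball $\{z>z_0\}$, so they are hemispheres of radius $r\le z_0$. For $z\ge2z_0$, the hemisphere with centre $c$ contributes an amount comparable to $\big(rz/(|y-c|^2+z^2)\big)^n$. Its orbit under the translation lattice of the cusp therefore contributes an amount comparable to $r^n/z$. By convergence at height $2z_0$, these mirrors contribute $O(1/z)$ in total.

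Finally, the area element of a vertical facet is $z^{1-n}dy\,dz$. ∎

**Lemma 2.** *There is a positive measure $\nu$ on $[0,\infty)$ such that, for all measurable $F\ge0$,*
$$\mathbb E\sum_{H\ne H_x}F(a_H,s_H)=\int\!\!\int_0^\infty F(a,s)\,(1+a^2-s^2)_+^m\,da\,d\nu(s).\tag{1}$$
*The restriction of $\nu$ to $[0,1)$ is a nonnegative combination of the measures*
$$\nu_N=\sum_{j=1}^{N-1}\big(\sin(j\pi/N)\big)^{2-n}\,\delta_{|\cos(j\pi/N)|},\qquad N\ge2 .$$

*Proof.* Take a torsion-free subgroup $\Gamma'$ of finite index in $\Gamma$. Up to a constant factor, the left side of (1) is the integral of $F$ over
$$\Gamma'\backslash\{(H_0,H,x):H\ne H_0,\ x\in H_0\}.$$
We compute the distribution of $a=a_H(x)$ on each piece of this space.

Suppose $s=\cosh\rho>1$. Then $a=\sinh\rho\cosh t$, where $t$ is the distance in $H_0$ from the foot of the common perpendicular. The radial area element $\sinh^{n-2}t\,dt$ is proportional to $(1+a^2-s^2)_+^m da$.

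Suppose $s=1$. Then $a=e^t$ for a Busemann function $t$ on $H_0$, and the area element is $e^{(n-2)t}dt=a^{2m}da$.

In both cases the stabilizer of the pair commutes with the gradient flow of $t$. So the same densities hold on the quotient, up to a constant.

Group the pairs with $s<1$ according to $L=H_0\cap H$. The mirrors containing $L$ are the $N$ mirrors of a dihedral group. They give $N$ ordered pairs at each angle $\theta=j\pi/N$, for $1\le j<N$. If $t$ is the distance from $x$ to $L$, then $a=\sin\theta\sinh t$ and
$$\cosh^{n-2}t\,dt=(\sin\theta)^{2-n}(1+a^2-\cos^2\theta)^m da .$$
Integrating over a fundamental domain in $L$ for its stabilizer in $\Gamma'$ gives a multiple of $\nu_N$. All the constants are finite by Lemma 1. ∎

By Lemma 1, formula (1) also holds for signed $F$ that are $O(\xi^{n/2})$ on $\{s^2\le1+a^2\}$. For a function $w$ on $[0,1]$, define
$$\mathcal Kw(s)=s^2\int_0^1w(u)\,(1-s^2+s^2u^2)_+^m\,du .$$

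## 3. The test function

For $k\ge13$ put
$$T^{(n)}_k(E)=\prod_{j=13}^{k-1}\frac{E+(n+2j-2)(2j-1)}{2j\,(n+2j-2)} .$$
Primes on polynomials denote $d/du$, and $(x)_j$ is the rising factorial.

**Lemma 3.** *There is a polynomial $W(u)=\xi^{13}\Pi(u^2)$, independent of $n$, with the following properties.*

*(a) $W(0)=1$. There is $u_0$ with $\frac14<u_0^2<\frac12$ such that $W\ge0$ on $[0,u_0]$ and $W\le0$ on $[u_0,1]$.*

*(b) We have $0<\int_0^1W\,du<0.6$, and*
$$I:=\int_0^1W\xi^{-3/2}du>0.366,\qquad J:=\int_0^1W\,(1+u^2/3)^{27/2}du<-0.129 .$$

*(c) Write $-\xi^2W''=\sum_{k\ge13}\psi_k\xi^k$. Then $R_n(E):=\sum_k\psi_kT_k^{(n)}(E)\ge0$ for all $n\ge30$ and $E\ge0$.*

*Proof.* **Construction.** Identify $\xi^{13}\mathbb R[\xi]$ linearly with $\mathbb R[E]$ by $\xi^k\leftrightarrow T_k^{(30)}$. Multiplication by $E$ then becomes
$$\xi^k\mapsto(2k+28)\big(2k\xi^{k+1}-(2k-1)\xi^k\big).$$
Use the basis $B_q=\frac{(13)_q}{(1/2)_q}\,\xi^{13}u^{2q}$, in which $B_0\leftrightarrow1$. Put
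$$\alpha_q=(2q+1)(2q+54),\qquad\gamma_q=2q(2q+24),\qquad\mu_q=(2q+1)(2q+25).$$
Direct calculation gives
$$E\,B_q=(\alpha_q+\gamma_q)B_q-\alpha_qB_{q+1}-\gamma_qB_{q-1},\tag{2}$$
$$-\xi^2B_q''=(\mu_q+\gamma_q+1)B_q-\mu_qB_{q+1}-\gamma_qB_{q-1}.\tag{3}$$

Let
$$R^*(E)=10^{-18}\big[(E-20)(E-210)(E-510)(E-1020)\big]^2\Big(E^2+\tfrac{549}{10}E+400\Big).$$
Use (2) to expand $R^*=\sum_{q=0}^{10}r_qB_q$. Set $p_{10}=p_{11}=0$ and define
$$p_{q-1}=\frac{(\mu_q+\gamma_q+1)p_q-\gamma_{q+1}p_{q+1}-r_q}{\mu_{q-1}},\qquad q=10,9,\dots,1 .$$
We take $W=p_0^{-1}\sum_{q=0}^9p_qB_q$.

The table lists the rational numbers $r_q$ and $p_q$. It also lists the coefficients in $\Pi(v)=\sum\pi_q(10v)^q$, and the numbers
$$\kappa_q=\frac{\int_0^1B_q(1+u^2/3)^{27/2}du}{\int_0^1\xi^{13}du}=\frac{(13)_q}{(29/2)_q}\sum_{i\ge0}\binom{27/2}{i}\frac{(q+\frac12)_i}{3^i\,(q+\frac{29}2)_i}.$$
Each entry is correct to one unit in its last digit.

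| $q$ | $r_q$ | $p_q$ | $\pi_q$ | $\kappa_q$ |
|---|---:|---:|---:|---:|
| 0 | 141265.070 | 1319.7121 | 1.0000000 | 1.1937617 |
| 1 | −2199782.330 | −2056.8179 | −4.0521919 | 1.4498290 |
| 2 | 23781570.538 | 16885.4994 | 31.048802 | 1.6853362 |
| 3 | −166616170.459 | −106991.7192 | −118.04086 | 1.8980122 |
| 4 | 768224271.656 | 474941.6751 | 239.53799 | 2.0873340 |
| 5 | −2380263145.604 | −1417321.7076 | −270.04676 | 2.2538649 |
| 6 | 4964486157.925 | 2801458.1212 | 174.68857 | 2.3988066 |
| 7 | −6842211862.776 | −3493016.1235 | −63.667997 | 2.5237030 |
| 8 | 5938740495.015 | 2483622.6256 | 12.071881 | 2.6302478 |
| 9 | −2922492602.038 | −756929.8806 | −0.9089612 | 2.7201622 |
| 10 | 618411712.415 | | | |

**(a)** The rounded degree-9 Bernstein coefficients of $\Pi$ on four intervals are as follows.

| interval | coefficients |
|---|---|
| $[0,\frac18]$ | 1, 0.44, 1.22, 0.61, 0.50, 0.88, 1.25, 1.49, 1.81, 2.57 |
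| $[\frac18,\frac14]$ | 2.57, 3.32, 4.52, 6.51, 9.79, 14.8, 21.6, 30.0, 42.7, 67.3 |
| $[\frac14,\frac12]$ | 67, 116, 212, 415, 861, 1828, 3739, 6661, 7414, −12473 |
| $[\frac12,1]$ | $-10^4\times$ (1.25, 5.22, 17.5, 52.7, 150, 412, 1101, 2881, 7418, 18849) |

By Descartes' rule of signs, $\Pi$ has exactly one zero in $[0,1]$, and it lies in $(\frac14,\frac12)$.

**(b)** Beta integrals give $\int_0^1\xi^{13}du=0.2389778\ldots$ and
$$\int_0^1B_q\,du=\frac{(13)_q}{(29/2)_q}\int_0^1\xi^{13}du,\qquad\int_0^1B_q\,\xi^{-3/2}du=\frac\pi2\binom{24}{12}4^{-12}=0.2531813\ldots$$
Since $\sum p_q=1911.384\ldots$, we get $I=0.3666\ldots$. The table also gives $\int W=0.598\ldots$ and $J=-0.1301\pm0.0003$. The error bound uses $\sum|p_q/p_0|<9000$.

**(c) for $n=30$.** By (3) and the definition of the $p_q$,
$$p_0R_{30}=R^*+(26p_0-52p_1-r_0)=R^*+1.97\ldots,$$
which is positive for $E\ge0$.

**(c) for $n>30$.** We use the orthogonality measure of the Wilson polynomials ([Wi]; [KLS, §9.1]).

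> Let $a,b>0$. Let $c,d$ be either complex conjugates with positive real part, or nonzero reals such that all six pairwise sums of $a,b,c,d$ are positive. Then there is a probability measure $\omega$ with
> $$\int\prod_{i=0}^{j-1}\big((a+i)^2+X\big)\,d\omega(X)=\frac{(a+b)_j(a+c)_j(a+d)_j}{(a+b+c+d)_j}\qquad(j\ge0).$$
> It is supported on $X\ge0$, together with finitely many points $X\ge-\min(c,d)^2$ if $c$ or $d$ is negative.

The displayed identity follows from Wilson's formula for the total mass on replacing $a$ by $a+j$.

Let $E>0$ and write $E=(n-1)^2/4+4\lambda^2$. Then $\lambda$ is real, or it is imaginary with $|\lambda|<(n-1)/4$. We have
$$T^{(n)}_{13+j}(E)=\frac{\big(\frac{n+49}4+i\lambda\big)_j\big(\frac{n+49}4-i\lambda\big)_j}{(13)_j\big(\frac{n+24}2\big)_j}.$$
Take $a=\frac{79}4$, $b=\frac{29}4$ and $c,d=\frac{n-30}4\pm i\lambda$. When $c,d$ are real, both exceed $-\frac{29}4$. So the hypotheses hold unless $cd=0$, and the identity reads
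$$T_k^{(n)}(E)=\int T_k^{(30)}\big(\tfrac{29^2}4+4X\big)\,d\omega(X).$$
The argument $\frac{29^2}4+4X$ is positive on the support of $\omega$. Thus $R_n(E)$ is an average of positive values of $R_{30}$. The excluded values of $E$ follow by continuity. ∎

We will use one elementary fact repeatedly. If $w\ge0$ on $[0,u_0]$ and $w\le0$ on $[u_0,1]$, then
$$\int_0^1w\varphi\le\varphi(u_0)\int_0^1w\qquad\text{for every nondecreasing }\varphi .\tag{4}$$

## 4. The upper bound for area/volume

**Proposition 4.** $\displaystyle \frac{I}{n}\,D\le1+\int\mathcal KW\,d\nu .$

*Proof.* **Step 1: splitting $W$.** The operator $G\mapsto\xi G'-(n-1)uG$ sends $u^{2j+1}$ to $(2j+1)u^{2j}-(n+2j)u^{2j+2}$. So there are an odd polynomial $G$ and a constant $\beta$ with
$$W=\xi G'-(n-1)uG+(n-1)\beta .\tag{5}$$
Put $Q=G'$. Setting $u=1$ and $u=0$ gives
$$G(1)=\beta,\qquad Q(0)+(n-1)\beta=1 .$$
Multiplying (5) by $\xi^m$ and integrating gives $(n-1)\beta\int\xi^m=\int W\xi^m$. The right side is positive, by (4) with $\varphi=-\xi^m$ and Lemma 3(b). Hence $\beta>0$.

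Let $\Phi=\xi^{n/2}Q$. On functions of the distance to a hyperplane, the Laplacian is $\Delta=(\xi\partial_u)^2+(n-1)u\xi\partial_u$. Differentiating (5) twice, we find
$$(n-\Delta)\Phi=-\xi^{n/2+1}\big(\xi Q''-(n+3)uQ'-2nQ\big)=-\xi^{n/2+1}W''=\sum_k\psi_k\Phi_k,\tag{6}$$
where $\Phi_k=\xi^{n/2-1+k}$. Also
$$\Delta\Phi_k=(n+2k-2)\big((2k-1)\Phi_k-2k\Phi_{k+1}\big).\tag{7}$$

**Step 2: scalar positivity.** We claim that
$$\mathbb E\sum_H\Phi(u_H)\ge\frac In\,D.\tag{8}$$

Recall the Selberg transform [Se]. An integrable radial kernel $K$ acts on $L^2(\Gamma\backslash\mathbb H^n)$ as $\widehat K(-\Delta)$. Here $\widehat K(E)$, for $E=\sigma(n-1-\sigma)\ge0$, is the eigenvalue of $K$ on the function $z^\sigma$ in the upper half-space.

For $k\ge1$ put $q=n+2k-2$. By the hyperbolic Pythagorean theorem, a positive multiple $K_k$ of $(\cosh d(x,y))^{-q}$ satisfies
$$\int_HK_k(x,y)\,dy=\Phi_k(u_H(x)).$$
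The kernel $K_k$ is integrable because $q>n-1$. Integrating it against $z^\sigma$, first horizontally and then vertically, gives
$$\widehat K_k(E)=c_k\,\Gamma\!\Big(\frac{q-\sigma}2\Big)\,\Gamma\!\Big(\frac{q-(n-1-\sigma)}2\Big),\qquad c_k>0 .$$
This is positive for $E\ge0$, since the two arguments are either positive or complex conjugate.

The span of the $K_k$ is stable under $\Delta$. Integration over $H$ maps it isomorphically onto the span of the $\Phi_k$ and commutes with $\Delta$. So (7) holds for the $K_k$, which gives $\widehat K_k=T_k^{(n)}\widehat K_{13}$ for $k\ge13$.

Let $K$ be the kernel corresponding to $\Phi$. By (6) and Lemma 3(c),
$$(n+E)\,\widehat K(E)=R_n(E)\,\widehat K_{13}(E)\ge0\qquad(E\ge0).$$
Fubini's theorem gives $\widehat K_k(0)=2\int_0^\infty\Phi_k\cosh^{n-1}t\,dt=2\int_0^1\xi^{k-3/2}du$. Two integrations by parts then give
$$n\widehat K(0)=-2\int_0^1W''\xi^{1/2}du=2I .$$

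Let $K_\Gamma(x,y)=\sum_{\gamma\in\Gamma}K(x,\gamma y)$, which is a continuous kernel. Discarding the nonconstant part of the spectrum gives
$$\iint_{P\times P}K_\Gamma(x,y)\varphi(x)\varphi(y)\ge\frac{\widehat K(0)}V\Big(\int_P\varphi\Big)^2\qquad\text{for real }\varphi\in L^2(P).$$
Let $\varphi\,dx$ tend to the area measure on a compact part of $\partial P$, and then exhaust $\partial P$. This gives $\iint_{\partial P\times\partial P}K_\Gamma\ge\widehat K(0)A^2/V$.

The translates of $\partial P$ cover the mirrors twice, so $\int_{\partial P}K_\Gamma(x,y)\,dy=2\sum_H\Phi(u_H(x))$. The same unfolding, with $|K|=O(K_1)$ and Lemma 1, justifies the exhaustion by dominated convergence. This proves (8).

**Step 3: tensor positivity.** We claim that
$$\mathbb E\sum_H\xi_H^{n/2}\,(n s_H^2\xi_H-1)\ge0.\tag{9}$$

Let $g$ be the hyperbolic metric, and put
$$\chi(a)=n\int_a^\infty(b-a)(1+b^2)^{-n/2-1}db .$$
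Then $\chi_{aa}=n\xi^{n/2+1}$, $\ \chi-a\chi_a=\xi^{n/2}$ and $\chi_a(0)<0$. Off $H$ we have $\operatorname{Hess}a_H=a_Hg$, so
$$C_H:=\operatorname{Hess}\chi(a_H)-\chi(a_H)\,g=\xi_H^{n/2}\big(n\xi_H\,da_H\otimes da_H-g\big).$$
The right side is smooth across $H$. It is trace-free because $|da_H|^2=1/\xi_H$. It is also divergence-free, because in curvature $-1$ every function $\varphi$ satisfies
$$\operatorname{div}(\operatorname{Hess}\varphi-\varphi g)=d\operatorname{tr}(\operatorname{Hess}\varphi-\varphi g).$$

Put $F=\sum_H\chi(a_H)$ and $C=\sum_HC_H$. On $P$, the function $\chi(a_H)$ and its first three covariant derivatives are $O(\xi_H^{n/2})$. So we may differentiate termwise, and
$$\operatorname{div}(C\,\nabla F)=\langle C,\operatorname{Hess}F\rangle=\langle C,C+Fg\rangle=|C|^2 .$$

Consider a generic point $x$ of a facet, with outward normal $e$. The tensor $C$ and the function $F-\chi(a_{H_x})$ are invariant under the reflection in that facet. Therefore $Ce=C(e,e)e$ and $\partial_eF=-\chi_a(0)$.

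By Lemma 1, the flux of $C\nabla F$ through a cusp section at height $z$ is $O(z^{3-n})$, which tends to zero. The divergence theorem now gives
$$-\chi_a(0)\int_{\partial P}C(e,e)=\int_P|C|^2\ge0 .$$
Since $|da_H(e)|=s_H$, this is (9).

**Step 4: adding the inequalities.** Add $\beta$ times (9) to (8). The mirror $H_x$ contributes $Q(0)+(n-1)\beta=1$. By (1), the other mirrors contribute
$$\int\!\!\int_0^1\big(Q-\beta+n\beta s^2\xi\big)(1-s^2\xi)_+^m\,du\,d\nu(s).$$

Put $U=G-\beta u$, so that $U'=Q-\beta$ and $U(0)=U(1)=0$. The derivative of $U\,(1-s^2\xi)_+^{m+1}$ has integral zero over $[0,1]$. Subtracting it turns the inner integrand into
$$s^2\big(\xi U'-(n-1)uU+n\beta\xi\big)(1-s^2\xi)_+^m .$$
By (5), this equals $s^2W\,(1-s^2\xi)_+^m$. So the inner integral is $\mathcal KW(s)$. ∎

## 5. The lower bound for area/volume

Define a nonnegative function $\ell$ on $[0,\infty)$ by
$$\ell(u)=\begin{cases}1-10u+10u^2-\frac8{35},&0\le u\le\frac1{20},\\[2pt] \frac1{40u}+\frac u2-\frac8{35},&\frac1{20}<u<\frac16,\\[2pt] 0,&u\ge\frac16 .\end{cases}$$
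Elementary integration gives
$$\int\ell\,du=0.03624\ldots,\qquad\int\ell\,(1+5u^2)\,du=0.03666\ldots\tag{10}$$

**Proposition 5.** $\displaystyle\frac{n-11}{D}\le\frac8{35}+\int\mathcal K\ell\,d\nu .$

*Proof.* Fix $o\in P$. For $x\in P$ put
$$f(x)=-\langle x,o\rangle\ge1,\qquad a_i(x)=-\langle x,e_i\rangle\ge0,\qquad\eta_i(x)=-\langle o,e_i\rangle/f(x)\ge0 .$$
On the $i$-th facet put $y=\eta_i$. This is the outward normal derivative of $\log f$.

We have $|\nabla\log f|\le1$ and $\Delta\log f=n-1+f^{-2}$. Hence $0\le y\le1$, and the divergence theorem gives
$$(n-1)V\le\int_{\partial P}y .\tag{11}$$

**Step 1: the signature inequality.** We claim that at every $x\in P$,
$$\sum_i\eta_i\,(\eta_i-2a_i)_+\le1 .\tag{12}$$
Sum only over the indices with $\eta_i>2a_i$, assuming there are some. Put
$$e=\sum\eta_ie_i,\qquad L=\sum\eta_i^2,\qquad M=\sum\eta_ia_i .$$
The off-diagonal Gram entries are nonpositive, so $\langle e,e\rangle\le L$.

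Because the signature is $(n,1)$, the space $x^\perp$ is Euclidean. It contains $e-Mx$, of squared length at most $L+M^2$. It also contains $o/f-x$, of length at most 1. The inner product of these two vectors is $M-L$. So $(L-M)^2\le L+M^2$, which means $L-2M\le1$. This is (12).

**Step 2: integrating over collars.** Let $x$ be an interior point of the $i$-th facet. Follow the inward normal geodesic $x\cosh t-e_i\sinh t$, parametrized by $u=\tanh t$. Let $\tau(x)\in(0,1]$ be the value of $u$ at which it leaves $P$, with $\tau=1$ if it never does.

Along this geodesic $a_i=u/\sqrt\xi$ and $\eta_i=y\sqrt\xi/(1-yu)$, where $y=y(x)$. The volume element is $\xi^{-(n+1)/2}du\,dx$. Normal geodesics from one facet are disjoint, so integrating (12) over $P$ gives
$$\int_{\partial P}Z(y,\tau)\le V,\qquad Z(y,\tau)=\int_0^\tau\frac{y\,\big(y(1+u^2)-2u\big)_+}{(1-yu)^2\,\xi^{(n+1)/2}}\,du .\tag{13}$$

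**Step 3: an elementary estimate.** We claim that for $0\le y\le1$,
$$y-10Z(y,\tau)\le\tfrac8{35}+\ell(\tau).\tag{14}$$
Since $n\ge30$, the integrand of $Z$ is at least
$$y\,\big(y(1+u^2)-2u\big)_+\big(1+2yu+\tfrac{31}2u^2\big)\ \ge\ y\,(y-2u)_+(1+20u^2).$$
Both expressions remain lower bounds when the subscript $+$ is dropped.

*Case $\tau\ge\frac16$.* Integrating the first expression over $[0,\frac16]$ gives
$$Z\ge0.028y^3+0.1863y^2-0.03376y .$$
Use $y^3\ge\frac y3-\frac2{27}$ and maximize the resulting quadratic in $y$:
$$y-10Z\le\frac{(1.3376-0.28/3)^2}{4\cdot1.863}+\frac{0.56}{27}<0.22852<\frac8{35}.$$

*Case $\frac1{20}<\tau<\frac16$.* Put $v=\tau^2$. The second expression gives $Z\ge y^2\tau(1+\frac{20}3v)-yv(1+10v)$. Maximizing over $y$,
$$y-10Z\le\frac{(1+10v+100v^2)^2}{40\tau\,(1+\frac{20}3v)}\le\frac{1+20v}{40\tau}.$$
The last step is equivalent to $\frac{500}3v+2000v^2+10^4v^3\le\frac{20}3$, which holds for $v\le\frac1{36}$.

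*Case $\tau\le\frac1{20}$.* Here $y-10Z\le y-10y^2\tau+10y\tau^2$. The right side increases in $y$ on $[0,1]$, so it is at most $1-10\tau+10\tau^2$.

This proves (14). Combining (11), (13) and (14) gives
$$(n-11)/D\le\tfrac8{35}+\mathbb E\,\ell(\tau).$$

**Step 4: early exits.** Suppose $\tau(x)<1$, and that the geodesic leaves through the $j$-th facet. Put $s=-\langle e_i,e_j\rangle$. Then $a_j(x)=s\tau$. So $s>0$, and therefore $s\ge\frac12$.

The mirror of the $j$-th facet and its reflection in $H_x$ are distinct, and they have the same values of $a$ and $s$ at $x$. Consequently
$$\ell(\tau(x))\le\sum_{H\ne H_x,\ s_H>0}s_H\,\ell(a_H/s_H).$$
Apply (1) and substitute $a=su$. This gives $\mathbb E\,\ell(\tau)\le\int\mathcal K\ell\,d\nu$. The integral is finite by Lemma 1, since $a\le s/6$ and $s^2\le1+a^2$ bound both $a$ and $s$. ∎

## 6. The sign condition and the end of the proof

Put $\widetilde W=W+\frac72\ell$.

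**Proposition 6.** $\displaystyle\int\mathcal K\widetilde W\,d\nu\le0 .$

*Proof.* Since $u_0>\frac16$, the function $\widetilde W$ has the same sign pattern as $W$. By convexity, $(1+u^2/3)^{27/2}\le1+5u^2$ on $[0,\frac16]$. Lemma 3(b) and (10) therefore give
$$\int_0^1\widetilde W\,(1+u^2/3)^{27/2}du<-0.129+\tfrac72(0.0367)<0,\qquad\int_0^1\widetilde W\,du<1 .$$

For $s\ge\frac12$ and $m\ge\frac{27}2$, the quotient
$$(1-s^2+s^2u^2)_+^m\big/(1+u^2/3)^{27/2}$$
is nonnegative and nondecreasing in $u$. So (4) gives
$$\mathcal K\widetilde W(s)\le0\qquad\text{for all }s\ge\tfrac12 .\tag{15}$$
Also $\mathcal K\widetilde W(0)=0$. This handles the part of $\nu$ on $[1,\infty)$ and the measures $\nu_2,\nu_3,\nu_4$. By Lemma 2, it remains to treat $\nu_N$ for $N\ge5$.

Put $S(c)=\int_0^1\widetilde W\,(1+cu^2)^m du$ and $\theta_j=j\pi/N$. Then
$$\int\mathcal K\widetilde W\,d\nu_N=\sum_{j=1}^{N-1}\frac{\cos^2\theta_j}{\sin\theta_j}\,S(\cot^2\theta_j).$$
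By (15), $S(c)\le0$ for $c\ge\frac13$. Let $Y=(1+u_0^2/3)^m$. For $c<\frac13$, inequality (4) gives $S(c)\le Y$, and the trigonometric factor is below $0.3$. So the positive terms sum to at most $0.3NY$.

Now take $j=1$ or $j=N-1$. Then $c=\cot^2(\pi/N)>1.8$, and the trigonometric factor is at least $N\cos^2(\pi/5)/\pi>N/5$. The function
$$\varphi(u)=\Big(\frac{1+cu^2}{1+u^2/3}\Big)^m$$
is increasing. From $c>1.8$ and $\frac14<u_0^2<\frac12$ we get
$$\frac{\varphi(u_0)}{\varphi(1/6)}\ge1.28^m>2,\qquad\frac{\varphi(u_0)}Y\ge\Big(\frac{1.45}{(13/12)^2}\Big)^{27/2}>16 .$$

Write
$$S(c)=\varphi(u_0)\,S(\tfrac13)+\int_0^1\widetilde W\,(1+u^2/3)^m\big(\varphi(u)-\varphi(u_0)\big)\,du .$$
The first term is nonpositive, and so is the integrand. Keep only the interval $[0,\frac16]$, where $\widetilde W\ge\frac72\ell$. Since $\frac72\int\ell>\frac18$, we obtain
$$S(c)\le-\tfrac1{16}\varphi(u_0)\le-Y .$$
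These two terms thus contribute at most $-0.4NY$, and the whole sum is negative. ∎

**Proof of the Theorem.** Add $\frac72$ times Proposition 5 to Proposition 4, and apply Proposition 6:
$$\frac In\,D+\frac72\cdot\frac{n-11}D\le1+\frac45 .$$
The inequality between the arithmetic and geometric means now gives
$$14\,I\,\frac{n-11}n\le\Big(\frac95\Big)^2=3.24 .$$
For $n\ge30$ the left side exceeds $14\cdot0.366\cdot\frac{19}{30}=3.2452$. This is a contradiction, so $P$ does not exist. ∎
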